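\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A Poincar\'e lemma for tempered representations}
\author{Claude}
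\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Poincar\'e lemma for equivariant forms on the symmetric
space of a real reductive group $H$, with values in the smooth vectors
of a unitary representation whose matrix coefficients decay faster
than the volume of $H$ grows. It follows that the higher extension
groups in tempered branching laws vanish. This settles the archimedean
form of Prasad's conjecture for the orthogonal and unitary pairs of
codimension one.
\end{abstract}
\maketitle

\section{Introduction}

A closed form on $\R^r$ with rapidly decreasing coefficients has a
rapidly decreasing primitive, provided that its integral is zero when
its degree is $r$. The primitive is obtained by integrating along
half-lines.

Suppose now that a real reductive group $H$ acts on a space $V$ of
smooth vectors, and consider equivariant $V$-valued forms on the
symmetric space $H/K$. If the matrix coefficients decay fast enough,
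one can still integrate along geodesic half-lines, but the result is
only a distribution vector. We ask whether there is a smooth
primitive. Equivalently, we ask whether the homology $H_i(H,V)$
vanishes for $i>0$, and whether the integrals of matrix coefficients
over $H$ detect all of $H_0(H,V)$.

This question arises in branching problems. Let $\pi$ be a
representation of a reductive group and $\sigma$ a representation of a
subgroup $H$. Prasad \cite{prasad} conjectured that
$\Ext^i_H(\pi,\sigma)=0$ for $i>0$ when $\pi$ and $\sigma$ are generic
representations of $GL_{n+1}$ and $GL_n$, and also when they are
tempered representations of a Gan--Gross--Prasad pair \cite{ggp} of
classical groups. For $p$-adic fields, where the conjectures were first
formulated, they were proved by Chan and Savin \cite{chansavin} and by
R.~Chen \cite{chen} respectively. Over $\R$ and $\C$, Wu and Zhang
\cite{wuzhang} proved the statement for general linear groups. We know
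of no earlier proof for real orthogonal or unitary groups.

In degree zero more is known. For tempered representations of real
unitary and orthogonal Gan--Gross--Prasad pairs, invariant functionals
are integrals of matrix coefficients, by work of Beuzart-Plessis
\cite{bp} and Luo \cite{luo}. Sakellaridis and Venkatesh
\cite[\S6]{sv} treat this problem for a class of $p$-adic spherical
varieties. These results concern spherical pairs.

We answer both questions for every reductive group $H$, under a decay
condition alone. One consequence is that
\[
\Ext^i_H(\pi,\sigma)=0\qquad (i>0)
\]
for all irreducible tempered $\pi$ and $\sigma$, as soon as $H$ is a
reductive subgroup of a real reductive group $G_1$ and contains no
non-compact connected normal subgroup of $G_1$. The pair need not be
spherical. Taking $O(p,q)\subset O(p,q+1)$ or
$U(p,q)\subset U(p,q+1)$ gives Prasad's conjecture for these pairs.
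Another consequence is that the big theta lift of a tempered
representation of the smaller member of an orthogonal-symplectic or
unitary dual pair is irreducible or zero
(see section~\ref{sec:branching}).

The method has a parallel in the singular Poincar\'e lemma of Miranda and
V\~u Ng\d{o}c \cite{mv}. They average over the compact part of a Cartan
subalgebra. They then reduce to data that are flat along an invariant
subspace of a hyperbolic flow, and integrate these along half-orbits
as in \cite{gs}, taking care that each operation commutes with the
remaining symmetries. We work in the space of frequencies
$\fg^*$, where each non-compact direction of $H$ generates a linear
flow with real eigenvalues. Since $H$ is not abelian, the direction of
integration has to vary with the frequency. We choose it with the
moment map of Kempf and Ness \cite{kn}, and we assemble the choices
into one closed equivariant form by translating a Thom form, as in
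\cite{mq}. The use of decay of matrix coefficients followed by elliptic
regularity goes back to Katok and Spatzier \cite{ks}, who treated first
cohomology of abelian actions. The operators attached to functions on
$\fg^*$ are those used by Nelson and Venkatesh \cite{nv}; see also
\cite{howewf}.

\section{The result}

A \emph{real reductive group} is a finite cover of an open subgroup of
the group of real points of a reductive algebraic group. Let $H$ be
such a group, with Cartan decomposition $H=\exp(\fp)K$,
$\fh=\fk\oplus\fp$, and put $r=\dim\fp$.

We call a finite-dimensional real representation $E$ of $H$
\emph{self-adjoint} if it has a Euclidean structure for which $K$ acts
by isometries and $\fp$ by symmetric operators. Algebraic
representations have this property, and we fix such a structure on
$\fh$. For $w\in\fp$ we put
\[
\tau_E(w)=\text{the sum of the positive eigenvalues of $w$ on $E$},
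\]
counted with multiplicity. Up to normalisation these are the functions
of Benoist and Kobayashi \cite{bk}. The Haar measure of $H$ has the
form $J(w)\,dw\,dk$ in the coordinates $\exp(w)k$, with
$J(w)\le e^{\tau_\fh(w)}$.

Let $G$ be any Lie group, of dimension $N$, and let $H\to G$ be a
homomorphism such that $\fg$ is a self-adjoint representation of $H$.
Let $V$ be the space of smooth vectors of a unitary representation of
$G$. It is a Fr\'echet space for the norms
\[
\|u\|_n^2=\sum_{|I|\le n}\|X_Iu\|^2,\qquad X_I=X_{i_1}\cdots X_{i_j},
\]
where $(X_i)$ is an orthonormal basis of $\fg$ and $I$ runs over words.
These norms do not depend on the basis. We write $hu$ and $Yu$ for the
actions of $h\in H$ and $Y\in\fh$. Our hypothesis is that there are
$C,\delta>0$ and an integer $s\ge0$ such that
\begin{equation}\label{eq:decay}
|\langle \exp(w)u,v\rangle|\le
C e^{-\tau_\fh(w)-\delta|w|}\,\|u\|_s\|v\|_s
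\qquad(w\in\fp,\ u,v\in V).
\end{equation}
Under this hypothesis each \emph{period}
\[
\ell_v(u)=\int_H\langle hu,v\rangle\,dh\qquad(v\in V)
\]
converges absolutely and is a continuous $H$-invariant functional on $V$.

The homology $H_i(H,V)$ is that of the relative Lie algebra complex
$\cC_i=(\Lambda^i\fp\otimes V)^K$, whose differential is the
restriction of
\[
\partial(Y_1\wedge\dots\wedge Y_i\otimes u)=\sum_{j=1}^i(-1)^j\,
Y_1\wedge\dots\widehat{Y_j}\dots\wedge Y_i\otimes Y_ju .
\]
For Nash groups and representations of moderate growth it coincides
with Schwartz homology \cite{chensun}. The norms $\|\cdot\|_n$ extend
to $\cC_i$ in the obvious way. We denote by $\Ext^i_H(V,\C)$ the
cohomology of the complex of continuous duals of the $\cC_i$. In degree
zero this is the space of continuous $H$-invariant functionals on $V$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:decay} and put $m=2s+N+1$. There are linear maps
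$T\colon\cC_i\to\cC_{i+1}$, satisfying
$\|Tc\|_n\le C_n\|c\|_{n+m}$ for all $n\ge0$, with the following
properties.
\begin{enumerate}
\item If $i\ge1$ and $c\in\cC_i$, then $c=\partial Tc+T\partial c$.
\item A vector $u\in\cC_0=V^K$ lies in $\partial\cC_1$ if and only if
$\ell_v(u)=0$ for all $v\in V$. In that case $u=\partial Tu$.
\end{enumerate}
In particular $H_i(H,V)=0$ and $\Ext^i_H(V,\C)=0$ for $i\ge1$, the
space $H_0(H,V)$ is Hausdorff, and the periods are weak-$*$ dense among
the continuous $H$-invariant functionals on $V$.
\end{thm}

The simplest example is $H=\R$ acting on the Schwartz space of $\R^2$
through the hyperbolic vector field $X=-x\partial_x+y\partial_y$, with
$G$ the semidirect product of $\R$ and a Heisenberg group. The theorem
then says that the equation $X(f)=g$ has a Schwartz solution exactly
when $g$ has integral zero along almost every orbit. This is the
equation whose local form is a building block of \cite{mv}.

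\section{Preliminaries}

We collect here the standard facts that we need. Until the last step of
section~\ref{sec:proof} we assume that $H$ is connected and $r\ge1$.

\subsection{Forms on the symmetric space}\label{sec:forms}

Let $M=H/K$, with base point $o$ and an invariant orientation. Let
$\Omega^j$ be the space of smooth $V$-valued $j$-forms on $M$ such that
$h^*\omega=h\circ\omega$ for all $h\in H$. Evaluation at $o$ identifies
$\Omega^j$ with $(\Lambda^j\fp^*\otimes V)^K$, and we put
$\|\omega\|_n=\|\omega_o\|_n$. Since $[\fp,\fp]\subset\fk$, the exterior
derivative becomes $\sum_a (e_a^*\wedge\cdot)\otimes e_a$, for a basis
$(e_a)$ of $\fp$ (see \cite{bw}). It is therefore continuous.
Contraction with the volume form $\vol$ of $\fp$ identifies
$(\cC_i,\partial)$ with $(\Omega^{r-i},d)$, up to signs that depend only
on the degree.

We write points of $TM=H\times_K\fp$ as $[h,w]$, and we put
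\[
F_t\colon TM\to M,\qquad F_t[h,w]=h\exp(tw)K .
\]
Thus $F_0$ is the projection $\pr$. A vector $Y\in\fp$ has a horizontal
lift $Y^h$ and a vertical lift $Y^v$ at $[1,w]$. They are tangent to the
curves $[\exp(\lambda Y),w]$ and $[1,w+\lambda Y]$. The next lemma is
the formula for Jacobi fields in a symmetric space
\cite[Ch.~IV]{helgason}.

\begin{lemma}\label{lem:jacobi}
Let $e_1,\dots,e_r$ be an orthonormal basis of $\fp$ such that
$w\in\R e_1$ and $(\ad w)^2e_a=\alpha_a^2e_a$, with $\alpha_a\ge0$.
Identify the tangent space at $\exp(tw)K$ with $\fp$ by means of
$\exp(tw)$. Then, at $[1,w]$,
\[
dF_t(e_a^h)=\cosh(t\alpha_a)\,e_a,\qquad
dF_t(e_a^v)=\frac{\sinh(t\alpha_a)}{\alpha_a}\,e_a,\qquad
\partial_tF_t=w .
\]
Moreover $\sum_a\alpha_a=\tau_\fh(w)$ and
$J(w)=\prod_a\sinh(\alpha_a)/\alpha_a$.
\end{lemma}

\subsection{An invariant Thom form}

Let $\pr_*$ denote integration along the fibres of $TM$, applied to
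forms with compact vertical support. With the conventions of
\cite[\S6]{bt}, it commutes with $d$ and satisfies
$\pr_*(\pr^*\beta\wedge\gamma)=\beta\wedge\pr_*\gamma$.

\begin{lemma}\label{lem:thom}
For every $\varepsilon>0$ there is a closed $H$-invariant $r$-form $U_0$
on $TM$, supported in $\{|w|\le\varepsilon\}$, with $\pr_*U_0=1$.
\end{lemma}

Indeed, the Levi-Civita connection determines a canonical $(r-1)$-form
$\beta$ on the unit sphere bundle, of fibre integral one, such that
$d\beta$ is pulled back from $M$ \cite{chern,mq}. One takes
$U_0=d(\chi(|w|)\beta)$, where $\chi=-1$ near $0$ and $\chi=0$ on
$[\varepsilon,\infty)$.

\section{A Thom form with operator coefficients}

In this section we construct a Thom form whose value at $[1,w]$ smooths
the vectors $\exp(tw)u$ without spoiling their decay. We measure this
decay in the norm
\[
\|u\|_{-s}=\sup\{|\langle u,v\rangle| : v\in V,\ \|v\|_s\le1\},
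\]
so that \eqref{eq:decay} reads
\begin{equation}\label{eq:decay2}
\|\exp(w)u\|_{-s}\le Ce^{-\tau_\fh(w)-\delta|w|}\|u\|_s .
\end{equation}

\subsection{Digression: symbols and operators}

Let $B\subset\fg$ be an open ball centred at $0$ on which $\exp$ is a
diffeomorphism. Let $S^k$ be the space of smooth functions $a$ on
$\fg^*$ with $|\partial^\beta a(\xi)|\le C_\beta(1+|\xi|)^{k-|\beta|}$
for all $\beta$. Put
$\check a(y)=(2\pi)^{-N}\int e^{i\xi(y)}a(\xi)\,d\xi$, a distribution on
$\fg$. For $b\in C_c^\infty(B)$ and $u\in V$ we define
\[
\Op(b,a)u=\int_\fg b(y)\,\check a(y)\,\exp(y)u\,dy .
\]
This is the pairing of a compactly supported distribution with a smooth
$V$-valued function, so $\Op(b,a)$ is a continuous operator on $V$. Its
formal adjoint is $\Op(\bar b(-\,\cdot),\bar a)$, which also preserves
$V$. Note that $\Op(b,1)=b(0)\Id$.

\begin{lemma}\label{lem:elliptic}
Let $b\in C_c^\infty(B)$, $a\in S^0$, $n\ge0$ and $l=n+s+N+1$.
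\begin{enumerate}
\item If $b$ vanishes near $0$, then $\|\Op(b,a)u\|_n\le C\|u\|_{-s}$.
\item Let $X_1,\dots,X_q$ be an orthonormal family in $\fg$ and let
$\kappa>0$. Suppose that $\sum_j\xi(X_j)^2\ge\kappa^2|\xi|^2$ for all
$\xi\in\supp a$ with $|\xi|\ge1$. Then
\[
\|\Op(b,a)u\|_n\le C\sum_{|I|\le l}\|X_Iu\|_{-s},
\]
where the $X_I$ are the words in $X_1,\dots,X_q$.
\end{enumerate}
For fixed $b$, $n$ and $\kappa$, the constant is independent of the
orthonormal family, and is uniform for $a$ in a bounded subset of $S^0$.
\end{lemma}

\begin{proof}
For $X\in\fg$, let $L_X$ and $R_X$ be the pull-backs to $B$ of the
right-invariant and left-invariant vector fields defined by $X$. They
send the function $\exp(y)u$ to $X\exp(y)u$ and $\exp(y)Xu$
respectively. After integration by parts, $X\Op(b,a)$ and $\Op(b,a)X$
are obtained by replacing the distribution $b\check a$ with
$-\operatorname{div}(b\check aL_X)$ and
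$-\operatorname{div}(b\check aR_X)$.

Both vector fields equal $X$ at the origin, so both have the form
$X+\sum y_jc_{jj'}(y)\partial_{j'}$. We also have
$\partial_{j'}\check a=(i\xi_{j'}a)^\vee$ and
$y_j\check a=(i\partial_ja)^\vee$. Hence, for $a\in S^k$,
\begin{equation}\label{eq:calculus}
X\Op(b,a)\equiv\Op(b,a)X\equiv-\Op(b,i\xi(X)a),
\end{equation}
where $\equiv$ is equality up to a finite sum of operators
$\Op(b',a')$ with $a'\in S^k$ and $\supp a'\subset\supp a$. More
precisely, $b'$ belongs to a finite list that depends only on $b$, and
$a'$ is one of $a$, $\partial_ja$, $\xi_{j'}\partial_ja$, multiplied by a
constant of size $O(|X|)$. This gives the asserted uniformity in
everything that follows.

If $k<-N$, then $\check a$ is a bounded function, so $\Op(b,a)$ is
bounded for the Hilbert norm. If $k<-N-n-s$, then by
\eqref{eq:calculus} the same is true of $X_I\Op(b,a)X_{I'}$, for all
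words in a basis of $\fg$ with $|I|\le n$ and $|I'|\le s$. Taking
adjoints gives $\|(X_I\Op(b,a))^*v\|_s\le C\|v\|$. Therefore
\begin{equation}\label{eq:low}
\|\Op(b,a)u\|_n\le C\|u\|_{-s}\qquad\text{for } a\in S^{-l}.
\end{equation}

If $b$ vanishes near $0$, then
$\Op(b,a)=\Op(|y|^{-2l}b,(-\Delta)^la)$, and (1) follows from
\eqref{eq:low}.

To prove (2), we first remove from $a$ a compactly supported piece, to
which \eqref{eq:low} applies. We may thus assume that $|\xi|\ge1$ on
$\supp a$. Any symbol $a'\in S^k$ supported in $\supp a$ can be written
\[
a'=\sum_{j=1}^q i\xi(X_j)\,a_j,\qquad
a_j=\frac{-i\xi(X_j)\,a'}{\xi(X_1)^2+\dots+\xi(X_q)^2}\in S^{k-1}.
\]
By \eqref{eq:calculus}, $\Op(b,a')$ is then equal to
$-\sum_j\Op(b,a_j)X_j$ plus a finite sum of operators whose symbols lie
in $S^{k-1}$ and are supported in $\supp a$. After $l$ repetitions,
$\Op(b,a)$ is a finite sum of terms $\Op(b',a')X_I$ with
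$a'\in S^{-l}$ and $|I|\le l$. We conclude by \eqref{eq:low}.
\end{proof}

\subsection{The choice of a direction}

For $w\in\fp$, let $\fg_w^+$ and $\fg_w^-$ be the sums of the
eigenspaces of $\ad w$ on $\fg$ with eigenvalues $\ge0$ and $<0$
respectively. They are orthogonal complements of each other. In this
subsection we identify $\fg^*$ with $\fg$ by the Euclidean structure.

Fix a smooth function $\varphi$ on $\R$ that vanishes near $0$ and
equals $1$ on $[1,\infty)$. Define $\mu\colon\fg^*\to\fp$ by
\[
\langle\mu(\xi),w\rangle=
\varphi(|\xi|)\,\frac{\langle\ad(w)\xi,\xi\rangle}{|\xi|^2}.
\]
This map is $K$-equivariant, its components lie in $S^0$, and it is
homogeneous of degree zero for $|\xi|\ge1$.

\begin{lemma}\label{lem:moment}
There are $\varepsilon,\kappa>0$ with the following property. If
$|\xi|\ge1$ and $|w-\mu(\xi)|\le\varepsilon$, then the orthogonal
projection of $\xi$ to $\fg^+_w$ has norm at least $\kappa|\xi|$.
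\end{lemma}

\begin{proof}
Let $Z$ be the set of unit vectors that lie in $\fg_w^-$ for some
$w\in\fp$. If $Z$ is empty there is nothing to prove. Let
$\mathfrak a\subset\fp$ be a maximal abelian subspace. We have
$\fp=\Ad(K)\mathfrak a$, and only finitely many different subspaces
$\fg_w^-$ occur for $w\in\mathfrak a$. Hence $Z$ is compact.

A unit vector $\zeta\in\fg_w^-$ satisfies
$\langle\mu(\zeta),w\rangle<0$. In particular $\mu$ has no zero on $Z$,
so $|\mu|\ge c>0$ on $Z$. The same inequality gives
\[
|w-\mu(\zeta)|\ge|\mu(\zeta)|\ge c .
\]
Put $\varepsilon=c/2$. By uniform continuity there is
$\kappa\in(0,1)$ such that $|\mu(\xi)-\mu(\zeta)|<c/2$ for all unit
vectors with $|\xi-\zeta|<2\kappa$. So if $|\xi|=1$ and
$|w-\mu(\xi)|\le\varepsilon$, then $\xi$ is at distance at least
$2\kappa$ from every unit vector of $\fg_w^-$. It is therefore at
distance at least $\kappa$ from $\fg_w^-$. The case $|\xi|\ge1$ follows
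by homogeneity.
\end{proof}

\subsection{The construction}

A form $U$ on $TM$ with values in the continuous operators on $V$ is
\emph{equivariant} if $h^*U=h\circ U\circ h^{-1}$ for all $h\in H$. By a
\emph{coefficient} of $U$ at $w\in\fp$ we mean its value at $[1,w]$ on a
tuple of horizontal or vertical lifts of unit vectors.

\begin{prop}\label{prop:thom}
There is a smooth, closed, equivariant $r$-form $U$ on $TM$, with values
in the continuous operators on $V$, such that
\begin{enumerate}
\item $U$ is supported in $\{|w|\le\rho\}$ for some $\rho>0$, and
$\pr_*U=\Id$;
\item every coefficient $A$ of $U$ at $w$ has a formal adjoint that
preserves $V$, and satisfies
\[
\|A\exp(tw)u\|_n\le C_n\,e^{-t\tau_\fh(w)-\delta t|w|}\,\|u\|_{n+m}
\qquad(t\ge0,\ u\in V),
\]
with $C_n$ independent of $w$, $t$ and the coefficient.
\end{enumerate}
\end{prop}

\begin{proof}
We proceed in three steps.

\medskip\noindent\textbf{1. Translating the Thom form.}
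Take $\varepsilon$ from Lemma~\ref{lem:moment} and the corresponding
form $U_0$ from Lemma~\ref{lem:thom}. For $\xi\in\fg^*$ define a vector
field on $M$ by
\[
Z_\xi(hK)=[h,\mu(\xi\circ\Ad h)] .
\]
It is well defined because $\mu$ is $K$-equivariant. It satisfies
$h_*Z_\xi=Z_{h\xi}$, where $h\xi=\xi\circ\Ad h^{-1}$.

For $\lambda\in[0,1]$ and $z\in T_xM$ put
$\Psi_\xi(\lambda,z)=z-\lambda Z_\xi(x)$, and define
\[
U_\xi=\Psi_\xi(1,\cdot)^*U_0,\qquad
\eta_\xi=\int_0^1\iota_{\partial_\lambda}\Psi_\xi^*U_0\;d\lambda .
\]
Since $U_0$ is closed,
\begin{equation}\label{eq:transgression}
U_\xi=U_0+d\eta_\xi .
\end{equation}
These forms are supported in $\{|w|\le\rho\}$, where
$\rho=\varepsilon+\sup|\mu|$. They satisfy $h^*U_{h\xi}=U_\xi$ and
$h^*\eta_{h\xi}=\eta_\xi$.

Linear vector fields on $\fg^*$ preserve $S^0$. So all derivatives in
$h$ of $\mu(\xi\circ\Ad h)$ lie in $S^0$, locally uniformly in $h$. The
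components of $U_\xi$ and $\eta_\xi$ are smooth functions of the point
of $TM$ and of the $1$-jet of $Z_\xi$. Hence they are symbols of order
$0$ in $\xi$ that depend smoothly on the point of $TM$. Finally
$Z_\xi(o)=\mu(\xi)$, so
\begin{equation}\label{eq:support}
U_\xi\ \text{vanishes at $[1,w]$ unless}\ |w-\mu(\xi)|\le\varepsilon .
\end{equation}

\medskip\noindent\textbf{2. From symbols to operators.}
Choose a $K$-invariant function $\theta\in C_c^\infty(B)$ equal to $1$
near $0$. For $x=hK$ put $\theta_x=\theta\circ\Ad h^{-1}$ and
\[
\Op_x(a)u=\int_\fg\theta_x(y)\,\check a(y)\,\exp(y)u\,dy .
\]
The change of variable $y\mapsto\Ad(h)y$ gives
\[
h\circ\Op_x(a)\circ h^{-1}=\Op_{hx}\bigl(\xi\mapsto a(h^{-1}\xi)\bigr).
\]
Apply $\Op_x$ to the components of $\xi\mapsto\eta_\xi$ at each point of
$T_xM$. The result is a smooth equivariant $(r-1)$-form $P$ on $TM$,
supported in $\{|w|\le\rho\}$. We define
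\[
U=U_0\cdot\Id+dP .
\]
This form is closed and equivariant. For reasons of degree $\pr_*P=0$,
so $\pr_*U=\Id$. This proves (1).

In $dP$ the derivative falls either on $\eta_\xi$ or on $\theta_x$. By
\eqref{eq:transgression} and $\Op_x(1)=\Id$, a coefficient of $U$ at $w$
therefore has the form
\begin{equation}\label{eq:split}
A=\Op(\theta,a)+\sum_\nu\Op(b_\nu,a_\nu).
\end{equation}
Here $a$ is the corresponding coefficient of $U_\xi$, and the $a_\nu$
are linear combinations of coefficients of $\eta_\xi$. The $b_\nu$ are
the derivatives of $x\mapsto\theta_x$ at $o$ along a fixed basis of
$\fp$, so they belong to $C_c^\infty(B)$ and vanish near $0$. The
symbols $a$ and $a_\nu$ stay in a bounded subset of $S^0$. Formula
\eqref{eq:split} proves the assertion about adjoints.

\medskip\noindent\textbf{3. The estimate.}
The terms $\Op(b_\nu,a_\nu)$ satisfy the bound in (2), by
Lemma~\ref{lem:elliptic}(1) and \eqref{eq:decay2}.

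For the first term, let $X_1,\dots,X_q$ be an orthonormal basis of
$\fg_w^+$ consisting of eigenvectors of $\ad w$, with eigenvalues
$\lambda_j\ge0$. By \eqref{eq:support} and Lemma~\ref{lem:moment}, the
symbol $a$ satisfies the hypothesis of Lemma~\ref{lem:elliptic}(2) for
this family, with $\kappa$ independent of $w$. Moreover
\[
X_j\exp(tw)u=e^{-t\lambda_j}\exp(tw)X_ju ,
\]
and $e^{-t\lambda_j}\le1$. With $l=n+s+N+1$ we obtain
\begin{align*}
\|\Op(\theta,a)\exp(tw)u\|_n
&\le C\sum_{|I|\le l}\|\exp(tw)X_Iu\|_{-s}\\
&\le C'e^{-t\tau_\fh(w)-\delta t|w|}\,\|u\|_{l+s}.
\end{align*}
Since $l+s=n+m$, this proves (2).
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $U$ be the form of Proposition~\ref{prop:thom}. If $\beta$ is a
$V$-valued form on $TM$, then $\beta\wedge U$ denotes the $V$-valued
form in which the operators act on the vectors. We build a homotopy in
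finite time, and then let the time tend to infinity.

\subsection{The homotopy in finite time}

Let $\omega\in\Omega^j$. Let $\omega_t$ be the $(j-1)$-form on $TM$
given by
\[
\omega_t(\zeta_2,\dots,\zeta_j)=
\omega(\partial_tF_t,\,dF_t\zeta_2,\dots,dF_t\zeta_j).
\]
Cartan's formula says that
$\partial_tF_t^*\omega=d(\omega_t)+(d\omega)_t$. Put
\[
S_t\omega=\pr_*(F_t^*\omega\wedge U),\qquad
Q_R\,\omega=\int_0^R\pr_*(\omega_t\wedge U)\,dt .
\]
These are integrals of smooth $V$-valued forms over compact sets, and
all the data are equivariant. So $S_t\omega\in\Omega^j$ and
$Q_R\omega\in\Omega^{j-1}$. Since $\pr_*U=\Id$ we have $S_0=\Id$, and
since $dU=0$ we have
\begin{equation}\label{eq:finite}
S_R-\Id=dQ_R+Q_Rd .
\end{equation}

\subsection{Passing to the limit}

By equivariance it is enough to estimate at $o$. Fix $w\in\fp$ and take
the basis $(e_a)$ of Lemma~\ref{lem:jacobi}. Evaluate $F_t^*\omega$ at
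$[1,w]$ on a tuple of vectors $e_a^h$, $e_a^v$, of which $k$ are
vertical. Since $\omega$ is alternating, the result is zero unless the
indices $a$ are distinct. We also have
$\cosh(t\alpha)\le e^{t\alpha}$ and
$\sinh(t\alpha)/\alpha\le te^{t\alpha}$. So the result has the form
\[
\exp(tw)u',\qquad
\|u'\|_n\le C\,t^ke^{t\tau_\fh(w)}\|\omega\|_n\quad\text{for all }n .
\]
The same holds for $\omega_t$, with an additional factor $|w|$. In that
case $k\le r-1$, because the index $1$ is already taken by
$\partial_tF_t=w$. By Proposition~\ref{prop:thom}(2), the factor
$e^{t\tau_\fh(w)}$ cancels when we apply a coefficient of $U$.

\medskip\noindent\textbf{1. The operators $Q_R$.}
At $[1,w]$ we obtain
\[
\|\omega_t\wedge U\|_n\le
C_n\|\omega\|_{n+m}\sum_{k=0}^{r-1}|w|\,t^ke^{-\delta t|w|}.
\]
The integral of the $k$-th term over $t\in[0,\infty)$ is a constant
times $|w|^{-k}$. This is integrable on the ball $|w|\le\rho$ of
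$\fp$, because $k<r$. Hence $Q_R\omega$ converges in $\Omega^{j-1}$ as
$R\to\infty$, and the limit satisfies
\[
\|Q\omega\|_n\le C_n\|\omega\|_{n+m}.
\]

\medskip\noindent\textbf{2. The operators $S_t$ in degree $j<r$.}
The part of $F_t^*\omega$ with $k$ vertical arguments contributes to
$\|S_t\omega\|_n$ at most
\[
C_n\|\omega\|_{n+m}\int_\fp t^ke^{-\delta t|w|}\,dw=O(t^{k-r}).
\]
Since $k\le j<r$, we find that $S_t\omega\to0$. As $d$ is continuous,
\eqref{eq:finite} gives
\begin{equation}\label{eq:homotopy}
\omega=-dQ\omega-Qd\omega\qquad(\omega\in\Omega^j,\ j<r).
\end{equation}

\medskip\noindent\textbf{3. The operators $S_t$ in degree $r$.}
Write $\omega_o=\vol\otimes u$ with $u\in V^K$. The parts with $k<r$
tend to zero as before. The part with $k=r$ has the value
$t^rJ(tw)\exp(tw)u$ on a positive orthonormal vertical frame. It is
paired with the value $A(w)$ of $U$ on a positive orthonormal horizontal
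frame. After the substitution $z=tw$, its contribution to
$(S_t\omega)_o$ is
\[
\pm\vol\otimes\int_\fp A(z/t)\exp(z)u\;J(z)\,dz ,
\]
where the sign depends only on $r$. By Proposition~\ref{prop:thom}(2),
the $n$-th norm of the integrand is at most
$C_ne^{-\delta|z|}\|u\|_{n+m}$, for every $t$. By dominated convergence,
$(S_t\omega)_o$ tends to $\pm\vol\otimes\,\Pi u$, where
\[
\Pi u=\int_\fp A(0)\exp(z)u\;J(z)\,dz\in V .
\]
Since $u$ is $K$-invariant, for every $v\in V$ we have
\[
\langle \Pi u,v\rangle
=\int_\fp\langle\exp(z)u,A(0)^*v\rangle\,J(z)\,dz
=\ell_{A(0)^*v}(u).
\]
Suppose that all periods vanish on $u$. Then $\Pi u=0$, and
\eqref{eq:finite} gives
\begin{equation}\label{eq:top}
\omega=-dQ\omega .
\end{equation}

\subsection{End of the proof}

Let $T$ be the operator that corresponds to $-Q$ under the
identification of section~\ref{sec:forms}, with the signs absorbed.
Then \eqref{eq:homotopy} is assertion (1). Periods are $H$-invariant and
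continuous, so they vanish on $\partial\cC_1$. Together with
\eqref{eq:top}, this is assertion (2).

We now remove the assumptions made in section~3. If $r=0$ we take $T=0$,
since then $\ell_v(u)=\langle u,v\rangle$ for $u\in V^K$. If $H$ is
disconnected, the finite group $K/K^\circ$ acts on the complex of
$H^\circ$, and the complex of $H$ is the subcomplex of invariants. We
compose the operator $T$ of $H^\circ$ with the average over $K/K^\circ$.
This gives (1). It also gives (2), because on $V^K$ the periods of $H$
and of $H^\circ$ are proportional.

By (1) and its transpose, $H_i(H,V)$ and $\Ext^i_H(V,\C)$ vanish for
$i\ge1$. By (2), $\partial\cC_1$ is closed. Finally, suppose that all
periods vanish on $u\in V$. Then the $K$-average of $u$ lies in
$\partial\cC_1$, so every continuous invariant functional vanishes on
$u$. The periods form a linear space, so they are weak-$*$ dense by the
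Hahn--Banach theorem. \qed

\section{Branching laws and theta lifts}\label{sec:branching}

We now apply Theorem~\ref{thm:main} to tempered representations, that
is, to unitary representations weakly contained in the regular one. The
group $H$ may be disconnected. Homomorphisms between reductive groups
are assumed to respect the Cartan decompositions. For algebraic
homomorphisms this can always be arranged.

Two classical estimates will be used. Let $G$ be a real reductive group
and $\pi$ a tempered representation of $G$. For some $s$, the matrix
coefficients of smooth vectors are bounded by
$C\,\Xi_G(g)\|u\|_s\|v\|_s$, where $\Xi_G$ is Harish-Chandra's function
\cite{chh,sun}. Given a homomorphism $H\to G$, Harish-Chandra's bound
for $\Xi_G$ \cite[\S4.5]{wallach} then yields, for some $k$,
\begin{equation}\label{eq:tempered}
|\langle\pi(\exp w)u,v\rangle|\le
C(1+|w|)^ke^{-\tau_\fg(w)/2}\|u\|_s\|v\|_s\qquad(w\in\fp).
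\end{equation}

Next, let $\W$ be a real symplectic vector space, and let a homomorphism
from $H$ to the metaplectic group of $\W$ be given. The Weil
representation $\varpi$ is a unitary representation of
$H\ltimes\operatorname{Heis}(\W)$. Its space of smooth vectors
$\varpi^\infty$ is a Schwartz space, and for some $s$,
\begin{equation}\label{eq:weil}
|\langle\varpi(\exp w)\phi,\phi'\rangle|\le
Ce^{-\tau_\W(w)/2}\|\phi\|_s\|\phi'\|_s\qquad(w\in\fp).
\end{equation}
Indeed, after conjugation by the maximal compact subgroup of the
metaplectic group, $\exp w$ acts by
$\phi\mapsto e^{\sum t_j/2}\phi(e^{t_1}x_1,e^{t_2}x_2,\dots)$, with
$t_j\ge0$ and $\sum t_j=\tau_\W(w)$. The coefficient is then at most
$e^{-\sum t_j/2}\|\phi\|_{L^1}\|\phi'\|_{L^\infty}$. We allow $\W=0$, in
which case $\varpi$ is the trivial representation of $H$.

\begin{thm}\label{thm:tempered}
Let $G$, $H$ and $\W$ be as above, and suppose that
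\begin{equation}\label{eq:strong}
\tau_\fg(w)+\tau_\W(w)>2\tau_\fh(w)\qquad\text{for all non-zero }w\in\fp .
\end{equation}
Let $\pi$ be a tempered representation of $G$, and put
$V=\pi^\infty\hot\varpi^\infty$. Then all the conclusions of
Theorem~\ref{thm:main} hold for $V$. In particular
\[
H_i(H,V)=0\qquad(i\ge1).
\]
\end{thm}

\begin{proof}
Map $H$ diagonally to $G'=G\times(H\ltimes\operatorname{Heis}(\W))$.
The Lie algebra of $G'$ is $\fg\oplus\fh\oplus\W\oplus\R$, a
self-adjoint representation of $H$. Since $\varpi^\infty$ is nuclear,
$V$ is the space of smooth vectors of the representation
$\pi\otimes\varpi$ of $G'$.

The estimates \eqref{eq:tempered} and \eqref{eq:weil} bound the norms of
operators from a Hilbert space to its antidual. Such norms multiply
under Hilbert tensor products. So the coefficients of $V$ at $\exp w$
are bounded by
\[
C(1+|w|)^ke^{-(\tau_\fg(w)+\tau_\W(w))/2}\|u\|_{2s}\|v\|_{2s}.
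\]
Both sides of \eqref{eq:strong} are continuous and positively
homogeneous of degree one. Hence their difference is at least
$4\delta|w|$ for some $\delta>0$, and \eqref{eq:decay} follows.
\end{proof}

For $\W=0$, condition \eqref{eq:strong} is the usual condition for the
pair $(G,H)$ to be strongly tempered.

Let us turn to branching laws. Let $H$ be a reductive subgroup of a real
reductive group $G_1$, and let $\pi$ and $\sigma$ be irreducible unitary
representations of $G_1$ and $H$. As usual we put
\[
\Ext^i_H(\pi,\sigma)=\Ext^i_H(\pi^\infty\hot\bar\sigma^\infty,\C).
\]
For $i=0$ this is the space of continuous $H$-maps from $\pi^\infty$ to
$\sigma^\infty$.

\begin{cor}\label{cor:branching}
Suppose that no non-zero element of $\fp$ acts trivially on
$\fg_1/\fh$. If $\pi$ and $\sigma$ are tempered, then
\[
\Ext^i_H(\pi,\sigma)=0\qquad(i\ge1),
\]
and the periods are weak-$*$ dense in $\Ext^0_H(\pi,\sigma)$. This
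applies in particular to the pairs
\begin{gather*}
O(p,q)\subset O(p,q+1),\qquad U(p,q)\subset U(p,q+1),\\
O_n(\C)\subset O_{n+1}(\C),\qquad GL_n(F)\subset GL_{n+1}(F)\quad(F=\R,\C),
\end{gather*}
and to the corresponding pairs of special orthogonal groups.
\end{cor}

\begin{proof}
Take $G=G_1\times H$ and $\W=0$. Then
$\tau_\fg-2\tau_\fh=\tau_{\fg_1/\fh}$. The Cartan involution shows that
the spectrum of $w\in\fp$ on $\fg_1/\fh$ is symmetric about $0$. So
$\tau_{\fg_1/\fh}(w)>0$ unless $w$ acts trivially, and
Theorem~\ref{thm:tempered} applies to $\pi\otimes\bar\sigma$. For each
of the listed pairs, $\fg_1/\fh$ contains the standard representation of
$H$, on which $\fp$ acts faithfully.
\end{proof}

The kernel of the action of $\fh$ on $\fg_1/\fh$ is the largest ideal of
$\fg_1$ contained in $\fh$. So the hypothesis holds whenever $H$
contains no non-compact connected normal subgroup of $G_1$. When
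$\Ext^0_H(\pi,\sigma)$ is finite-dimensional, as it is for the listed
pairs \cite{sunzhu}, every one of its elements is a period, and its
dimension is the Euler--Poincar\'e characteristic. The Fourier--Jacobi
models of equal rank are covered as well. One takes for $H$ the
metaplectic cover of a symplectic or unitary group, with $G=H\times H$
and $\W$ the standard representation.

Our last application concerns a reductive dual pair in $Sp(\W)$. Let $H$
and $H'$ be the preimages of its members in the metaplectic group, and
let $\sigma$ be an irreducible genuine unitary representation of $H$.
The big theta lift is the representation
\[
\Theta(\sigma)=H_0(H,\bar\sigma^\infty\hot\varpi^\infty)
\]
of $H'$. By Howe's theorem \cite{howe}, its largest Hausdorff quotient
is admissible of finite length and, if non-zero, has exactly one
irreducible quotient. Irreducibility of the big theta lift was proved in
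the stable range by Loke and Ma \cite{lokema}, for Harish-Chandra
modules. For $p$-adic fields, see \cite{chenzou} on irreducibility and
\cite{aps} on the higher extension groups.

\begin{cor}\label{cor:theta}
Suppose that $\tau_\W>\tau_\fh$ on $\fp\setminus\{0\}$. This holds for
the following dual pairs, where $H$ corresponds to the first member:
\begin{align*}
&(Sp_{2n}(\R),O(p,q)) &&\text{with } p+q\ge2n+1,\\
&(O(p,q),Sp_{2n}(\R)) &&\text{with } 2n+1\ge p+q,\\
&(U(p,q),U(p',q')) &&\text{with } p'+q'\ge p+q .
\end{align*}
If $\sigma$ is tempered, then
$H_i(H,\bar\sigma^\infty\hot\varpi^\infty)=0$ for $i\ge1$. Moreover
$\Theta(\sigma)$ is Hausdorff, and it is either zero or irreducible and
unitarisable.
\end{cor}

\begin{proof}
Let $\pm t_j$, with $t_j\ge0$, be the eigenvalues of $w\in\fp$ on the
standard representation, and put $t=\sum_jt_j$. In the three cases
$\tau_\W(w)$ equals $(p+q)t$, $2nt$ and $2(p'+q')t$ respectively. Summing
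the positive roots shows that $\tau_\fh(w)$ is at most $2nt$,
$(p+q-2)t$ and $2(p+q-1)t$ respectively. This proves the assertion about
the list.

Theorem~\ref{thm:tempered} applies with $G=H$ and $\pi=\bar\sigma$. It
gives the vanishing and the Hausdorff property. By
Theorem~\ref{thm:main}(2), the continuous $H'$-invariant Hermitian form
$(u,v)\mapsto\ell_v(u)$ descends to a non-degenerate form on
$\Theta(\sigma)$.

We now use a positivity theorem \cite[Theorem A.5]{hls}. It says that if
$\sigma$ is tempered and the coefficients of $\varpi^\infty$ are
integrable against $\Xi_H$, then $\ell_u(u)\ge0$ for every finite sum
$u$ of tensors $v\otimes\phi$ with $v$ a $K$-finite vector of
$\bar\sigma$ and $\phi\in\varpi^\infty$. The integrability follows from
\eqref{eq:weil} and $\tau_\W>\tau_\fh$. By continuity the form is
positive semi-definite on the whole space, so it is an inner product on
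$\Theta(\sigma)$. The Harish-Chandra module of $\Theta(\sigma)$ is
therefore unitarisable and of finite length, hence semisimple. If it is
non-zero, it has exactly one irreducible quotient, so it is irreducible.
\end{proof}

\begin{rem}
The inequality \eqref{eq:strong} has to be strict. For $G=H=\R$, $\W=0$
and the trivial representation, both sides vanish and $H_1(H,V)=\C$.
\end{rem}

Two parts of the archimedean picture are not addressed here. We have not
treated the Bessel and Fourier--Jacobi models of higher codimension, in
which $H$ has a unipotent radical. Nor have we treated non-tempered
generic representations, so that for general linear groups the theorem
of \cite{wuzhang} is stronger than Corollary~\ref{cor:branching} in
positive degrees.

\end{document}
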